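\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bx}{\bm{x}}
\newcommand{\eps}{\epsilon}
\newcommand{\ov}{\overline}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\cls}{C_{\mathrm{LS}}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}

\title[Logarithmic Sobolev inequalities for singular systems]{Logarithmic Sobolev inequalities for stochastic systems with singular kernels}
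\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N$ Brownian particles on the torus with independent initial positions and a singular mean field interaction. We prove that their joint law at time $t$ satisfies a logarithmic Sobolev inequality whose constant does not depend on $N$. The interaction can be any of the $W^{-1,\infty}$ kernels of Jabin and Wang that lies in $L^p$ for some $p>2d/(d+2)$. No smallness, symmetry or gradient structure is assumed. For divergence-free drifts and Lipschitz initial densities, the constant is also independent of $t$. This covers the two-dimensional point vortex model at every positive viscosity, with circulations of either sign. The main tool is a Harnack-type inequality, uniform in $N$, for the conditional density of one particle given all the others.
\end{abstract}

\maketitle

\section{Introduction}

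\subsection{Stochastic particle systems}

Fix $d,N\geq2$, vector fields $F,K:\T^d\to\R^d$ and weights $a_{ij}\in[-1,1]$. The object of this paper is the law $\rho^N_t$ of the solution of
\begin{equation}\label{system}
dX^i_t=\Big(F(X^i_t)+\frac1N\sum_{j\ne i}a_{ij}K(X^i_t-X^j_t)\Big)dt+\sqrt2\,dW^i_t,\qquad \rho^N_0=\rho^1_0\otimes\dots\otimes\rho_0^{(N)},
\end{equation}
where the $W^i$ are independent Brownian motions. We write $\rho_0^i$ for the $i$-th factor of the initial law. If $b=(b^1,\dots,b^N)$ denotes the drift in \eqref{system}, the generator is $L=\Delta+b\cdot\nabla$, and $\rho^N$ solves the Liouville equation
\begin{equation}\label{liouville}
\partial_t\rho^N=\Delta\rho^N-\dv(b\rho^N)\qquad\text{on }\T^{dN}.
\end{equation}
The main example is the stochastic vortex model. There $d=2$, $F=0$, $K$ is the periodic Biot--Savart kernel, and $a_{ij}$ is the circulation of the $j$-th vortex. Its mean field limit is the vorticity form of the Navier--Stokes equation; see \cite{FHM}.

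Jabin and Wang \cite{JW} proved that, when $K$ and $\dv K$ belong to $W^{-1,\infty}$, the entropy of $\rho^N_t$ relative to the tensorized mean field solution is bounded uniformly in $N$. Guillin, Le Bris and Monmarch\'e \cite{GLM} made this uniform in time for divergence-free kernels. Jackson and Zitridis \cite{JZ} extended the estimate of \cite{JW} to a controlled version of \eqref{liouville}. They deduced that the empirical measure obeys the Wasserstein tail bounds known for independent samples.

For regular interactions much more is true. When the drift is Lipschitz, $\rho^N_t$ satisfies logarithmic Sobolev and transport inequalities with constants independent of $N$. These control the fluctuations of every function of the $N$ particles in terms of its gradient; see Malrieu \cite{Mal} for convex potentials and Delarue, Lacker and Ramanan \cite{DLR} for transport inequalities with Lipschitz drifts. The proofs use a pointwise bound on $\nabla b$, and it is pointed out in \cite{JZ} that the approach of \cite{DLR} fails for singular $K$. This leaves open whether the inequalities themselves remain true.

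The uniform functional inequalities that we know of for singular systems concern other measures. For equilibrium measures of gradient systems, which are explicit, we refer to the work of Guillin, Liu, Nectoux and Wu \cite{GLNW} on Coulomb gases, and to their account of Rosenzweig's theorem on the planar Coulomb gas. For the one-particle mean field limit, logarithmic Sobolev inequalities are proved in \cite{GLM,MRW}. The measure $\rho^N_t$ is not explicit. The maximum principle compares it with a product measure only up to a factor $e^{CN}$, and the Biot--Savart kernel is not square integrable, which obstructs the use of Girsanov's theorem.

\subsection{Our results}

We show that the logarithmic Sobolev inequality does hold, under the following hypotheses.

\begin{assumption}\label{assump}
There are a matrix field $V$, a vector field $\Phi$, an exponent $p>2d/(d+2)$ and a constant $C_0\geq1$ such that $K=\dv V$, $\dv K=\dv\Phi$, and
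\[
\|V\|_\infty+\|\Phi\|_\infty+\|K\|_p+\|F\|_\infty\le C_0,\qquad C_0^{-1}\le\rho^i_0\le C_0\quad\text{for all }i.
\]
We say that the system is \emph{incompressible} if also $\dv K=\dv F=0$.
\end{assumption}

As in \cite{JZ}, the singular system is understood as a limit of mollified ones; see Definition \ref{def.adm}.

\begin{theorem}\label{thm.lsi}
Let Assumption \ref{assump} hold and let $T>0$. There is a constant $\cls$, depending only on $d,p,C_0$ and $T$, such that for all $N\geq2$ and $t\in[0,T]$, every admissible law $\rho^N_t$ satisfies
\begin{equation}\label{lsi}
\Ent_{\rho^N_t}(u^2)\le\cls\sum_{i=1}^N\int|\nabla_{x^i}u|^2\,d\rho^N_t\qquad\text{for all Lipschitz }u:\T^{dN}\to\R.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm.unif}
Suppose in addition that the system is incompressible and that $\|\nabla\rho_0^i\|_\infty\le C_0$ for all $i$. Then \eqref{lsi} holds for all $N\ge2$ and all $t\ge0$, with $\cls$ depending only on $d$, $p$ and $C_0$.
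\end{theorem}

\begin{remark}
Let $K$ have mean zero and $|K(x)|\le C/|x|$. Then $K\in L^p$ for all $p<d$. The Hardy and Poincar\'e inequalities give $|\int K\varphi|\le C\|\nabla\varphi\|_1$, so $K=\dv V$ with $V$ bounded. Thus the theorems apply to every such kernel that is divergence-free, and in particular to the Biot--Savart kernel. Since $C_0$ is arbitrary, a change of time covers every positive viscosity. Theorem \ref{thm.lsi} also applies to every bounded measurable kernel of mean zero, and it appears to be new even in that case.
\end{remark}

The usual consequences of \eqref{lsi} follow. We write $m^N_{\bx}=\frac1N\sum_i\delta_{x^i}$, and ${\bf d}_k$ for the $k$-Wasserstein distance.

\begin{corollary}\label{cor}
In the setting of either theorem, $\rho=\rho^N_t$ satisfies the Poincar\'e and Talagrand inequalities
\[
\Var_\rho(u)\le\frac{\cls}2\int|\nabla u|^2d\rho,\qquad {\bf d}_2(\nu,\rho)^2\le\cls H(\nu|\rho).
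\]
Every $1$-Lipschitz $u$ satisfies $\rho(u\ge\int u\,d\rho+r)\le e^{-r^2/\cls}$ for $r>0$. In particular, for $k\in[1,2]$, $\eps>0$ and any probability measure $m$ on $\T^d$,
\[
\rho\Big(\Big|{\bf d}_k(m^N_{\bx},m)-\int{\bf d}_k(m^N_{\bx},m)\,d\rho\Big|\ge\eps\Big)\le2e^{-N\eps^2/\cls}.
\]
\end{corollary}

The idea of the proof is to follow the entropy of one particle \emph{conditionally on all the others}. Given $g>0$, put $g_s=e^{(t-s)L}g$. Then $f_s=g_s\rho^N_s$ solves the controlled Liouville equation of \cite{JZ},
\begin{equation}\label{controlled}
\partial_sf=\Delta f-\dv\big((b+2\nabla\log g_s)f\big).
\end{equation}
We compare the relative entropy of $f_s$ and $\rho^N_s$ with that of their $(N-1)$-particle marginals. The entropies of marginals were studied by Lacker \cite{Lac} in order to obtain sharp local propagation of chaos, and we use the same computation at the top of the hierarchy. No derivative of the drift appears in it. For bounded $K$ it gives at once an approximate tensorization of entropy in the sense of \cite{CMT}; see Remark \ref{rem.bounded}.

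For singular $K$ we need to know that the conditional law of a particle is spread out, even when the other particles are in a very atypical configuration. For $h>0$ on $\T^{dN}$ and a fixed index $i$, define a function of $\bx^{-i}=(x^j)_{j\ne i}$ by
\[
R_P(h)=\Big(\int h^P\,dx^i\Big)^{1/P}\Big(\int h^{-P}\,dx^i\Big)^{1/P}\ \ge1.
\]
For $P=\infty$ this would be the Harnack quotient $\sup h/\inf h$ in the variable $x^i$.

\begin{theorem}\label{thm.harnack}
Let the data be smooth and satisfy Assumption \ref{assump}, and let $A,P,\lambda\ge1$. Let $h_t$ be either $\rho^N_t$ or $e^{tL}h_0$, where $h_0$ is Lipschitz, does not depend on $x^i$, and satisfies $|\log h_0|\le AN$. There are $C$ and $N_0$, depending only on $A,P,\lambda,C_0$ and $T$, such that
\[
\int R_P(h_t)^{\lambda N}\,d\bx^{-i}\le e^{CN}\qquad\text{for }N\ge N_0,\ t\le T.
\]
In the incompressible case $C$ and $N_0$ do not depend on $T$.
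\end{theorem}

Comparing positive and negative powers of a solution goes back to Moser \cite{Mos}. His iteration gives constants that depend on the dimension, and we use a single monotonicity formula in its place. Our last steps, in which one-particle inequalities give an inequality with a defect and Rothaus' lemma removes the defect, follow a pattern also used at equilibrium in \cite{GLNW}.

\begin{remark}
Compared with \cite{JZ}, we ask less of $F$ and $\rho_0$, but we ask for $K\in L^p$ in place of $K\in L^1$. In dimension two any $p>1$ is enough. The $L^p$ bound is not used in Theorem \ref{thm.harnack}, and we do not know whether Theorem \ref{thm.lsi} needs it. Coulomb gradient flows do not satisfy the condition on $\dv K$ and are not treated here.
\end{remark}

\section{Notation and Preliminaries}

\subsection{Notation and some definitions}

The torus has unit volume, $\|\cdot\|_m$ is the norm of $L^m$ for Lebesgue measure, and measures are identified with their densities. We write $H(f|\mu)=\int f\log(f/\mu)$ and $I(f|\mu)=\int f|\nabla\log(f/\mu)|^2$, and we omit $\mu$ when it is Lebesgue measure. For $g\ge0$,
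\[
\Ent_\mu(g)=\int\sB\big(g,\textstyle\int g\,d\mu\big)\displaystyle\,d\mu=\inf_{c>0}\int\sB(g,c)\,d\mu,\qquad\sB(u,v)=u\log\frac uv-u+v.
\]
Up to absolute constants,
\begin{equation}\label{Bequiv}
\sB(u,v)\asymp(\sqrt u-\sqrt v)^2\big(1+\log_+(u/v)\big).
\end{equation}
We use the Gibbs inequality $\int\varphi\,df\le H(f|\mu)+\log\int e^\varphi d\mu$. For $\gamma>1$ and $\gamma'=\gamma/(\gamma-1)$, Jensen's inequality gives
\begin{equation}\label{jensen}
\Ent_\mu(g)\le\gamma'\|g\|_{L^1(\mu)}\log\frac{\|g\|_{L^\gamma(\mu)}}{\|g\|_{L^1(\mu)}}\le\gamma'\|g\|_{L^\gamma(\mu)}.
\end{equation}

\begin{definition}\label{def.adm}
Let $\rho^{N,\delta}_t$ be the law of \eqref{system} when $F$ and $K$ are convolved with a standard mollifier at scale $\delta$. An \emph{admissible law} $\rho^N_t$ is any weak limit point of $\rho^{N,\delta}_t$ as $\delta\to0$.
\end{definition}

Admissible laws exist by compactness, and they include the admissible entropy solutions of \cite{JZ}. If $F$ is smooth, $K$ is smooth away from the origin and \eqref{system} has a solution without collisions, then the mollified solutions converge to it, so its law is the only admissible one.

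Mollification preserves our hypotheses, and for smooth $u$ the inequality \eqref{lsi} passes to weak limits. The limits have densities by Lemma \ref{lem.moments} below, so \eqref{lsi} then extends to Lipschitz $u$. \emph{We therefore assume from now on that $F,K,V,\Phi$ and the $\rho_0^i$ are smooth.} We also assume $p\le2$ and $T\ge1$, and we write $\rho_t=\rho^N_t$.

Times lie in $[0,T]$. The constants $C$ and $N_0$ may change from line to line. They depend only on $d,p,C_0,T$ and the parameters named in the statement at hand. \emph{In the incompressible case, the constants in all the lemmas and in Proposition \ref{prop.fisher} are independent of $T$.}

Let $\beta$ be defined like $b$, with $\Phi$ in place of $K$. Then
\begin{equation}\label{beta}
\dv_{x^i}b^i=\dv_{x^i}\beta^i,\qquad|\beta^i|\le C_0,
\end{equation}
so $b$ can be replaced by $\beta$ when it is integrated against a gradient. In the incompressible case we take $\beta=0$ and $\Phi=0$. For a probability density $n$ on $\T^d$, integration by parts gives
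\begin{equation}\label{Kfisher}
\|K*n\|_\infty+\|(\dv K)*n\|_\infty\le C_0\|\nabla n\|_1\le C_0\,I(n)^{1/2}.
\end{equation}

When an index $i$ is fixed we write $y=x^i$. A \emph{fiber} is a set on which $\bx^{-i}$ is constant. On a fiber, norms and convolutions are taken in $y$. The marginal of $f$ in $\bx^{-i}$ is $f^{-i}$. The fields $b^{-i}$ and $\beta^{-i}$ on $\T^{d(N-1)}$ are obtained from $b$ and $\beta$ by deleting particle $i$. The conditional density of that particle is $w_t=\rho_t/\rho^{-i}_t$, and $R_P(w_t)=R_P(\rho_t)$. For $g>0$ we set
\[
E^i_tg=\int g\,w_t\,dy,\qquad D^i_t(g)=\int\Ent_{w_t}(g)\,d\rho^{-i}_t,\qquad\cI^i_t(g)=4\int|\nabla_{x^i}\sqrt g|^2\,d\rho_t,\qquad\cI_t=\sum_i\cI^i_t.
\]
The functionals $\Ent$, $D^i_t$ and $\cI^i_t$ are convex and homogeneous of degree one, hence subadditive. Since $\rho_0$ is a product measure, the tensorization of entropy gives
\begin{equation}\label{tensor}
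\Ent_{\rho_0}(g)\le\sum_iD^i_0(g).
\end{equation}

Given a terminal time $t$ and a positive Lipschitz function $g$, we always write $g_r=e^{(t-r)L}g$. This evolution is linear and preserves order and constants. The function $g_r$ is smooth for $r<t$, is continuous up to $r=t$, and has a bounded gradient, which justifies the computations below. For a given interval $[s,t]$ we put
\[
Q^i(g)=D^i_s(g_s)+\int_s^t\cI^i_r(g_r)\,dr,\qquad Q(g)=\int_s^t\cI_r(g_r)\,dr\le\sum_iQ^i(g).
\]
These functionals are subadditive as well.

\subsection{Preliminary results}

\begin{lemma}\label{lem.moments}
For every $m\in\R$ we have $\int\rho_t^m\,d\bx\le e^{CN}$.
\end{lemma}

\begin{proof}
For $m\in[0,1]$ use Jensen's inequality. Otherwise $m(m-1)>0$, and by \eqref{beta}
\[
\frac d{dt}\int\rho^m=m(m-1)\int\rho^m\big(\beta\cdot\nabla\log\rho-|\nabla\log\rho|^2\big)\le\frac{m(m-1)}4\|\beta\|_\infty^2\int\rho^m.
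\]
Now use $\|\beta\|_\infty^2\le C_0^2N$ and $C_0^{-N}\le\rho_0\le C_0^N$.
\end{proof}

A bound on $R_P$ yields weighted Sobolev inequalities.

\begin{lemma}\label{lem.sob}
Let $\ell\ge2$, $2<q<2\ell/(\ell-2)$ and $q_0=1+q/2$. Let $P$ be large enough in terms of $\ell$ and $q$. Let $w>0$ be a probability density on $\T^\ell$ and put $R=\|w\|_P\|1/w\|_P$. Then, for $\eps>0$ and Lipschitz $\psi$,
\begin{align}
\|\psi\|_q^2&\le R\int\big(\eps|\nabla\psi|^2+C_\eps\psi^2\big)w,\label{sob1}\\
\|\psi-c\|^2_{L^{q_0}(w)}&\le CR^2\int|\nabla\psi|^2w.\label{sob2}
\end{align}
Here $c=\int\psi w$. If $\psi\ge0$, one may also take $c=\|\psi\|_{L^2(w)}$.
\end{lemma}

\begin{proof}
Both factors of $R$ are at least one. Choose $r\in(1,2)$ with $1/r-1/\ell<1/q$. For large $P$, H\"older's inequality gives
\[
\|u\|_r^2\le R\|u\|^2_{L^2(w)},\qquad\|u\|^2_{L^{q_0}(w)}\le R\|u\|_q^2.
\]
The compactness of the embedding $W^{1,r}\subset L^q$ now gives \eqref{sob1}. The Sobolev--Poincar\'e inequality gives \eqref{sob2} with $\ov\psi=\int\psi$ in place of $c$. Both stated choices of $c$ are within $\|\psi-\ov\psi\|_{L^2(w)}$ of $\ov\psi$.
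\end{proof}

The next lemma is a form of the data processing inequality.

\begin{lemma}\label{lem.compare}
We have
\begin{equation}\label{entid}
\Ent_{\rho_t}(g)=\Ent_{\rho_s}(g_s)+Q(g).
\end{equation}
Moreover, there is an absolute constant $c_0\ge1$ such that, if $0<u\le4v$ are Lipschitz and $\mathsf h=\int(\sqrt u-\sqrt v)^2d\rho_t$, then
\[
Q^i(u)\le c_0\big(\mathsf h+Q^i(v)\big),\qquad Q(u)\le c_0\big(\mathsf h+Q(v)\big).
\]
\end{lemma}

\begin{proof}
For any positive $u$ and $v$, the chain rule gives $(\partial_r+L)\sB(u_r,v_r)=u_r|\nabla\log(u_r/v_r)|^2$. Hence
\begin{equation}\label{dp}
\int\sB(u_s,v_s)\,d\rho_s+\int_s^t\!\!\int u_r\Big|\nabla\log\frac{u_r}{v_r}\Big|^2d\rho_r\,dr=\int\sB(u,v)\,d\rho_t.
\end{equation}
The choice $u=g$, $v=\int g\,d\rho_t$ gives \eqref{entid}.

If $u\le4v$, the right side of \eqref{dp} is at most an absolute multiple of $\mathsf h$, by \eqref{Bequiv}. Also $u_r\le4v_r$, so
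\[
u_r|\nabla_{x^i}\log u_r|^2\le2u_r|\nabla_{x^i}\log(u_r/v_r)|^2+8v_r|\nabla_{x^i}\log v_r|^2.
\]
This handles the time integrals. For the term $D^i_s$, observe that for numbers $u\le4v$ and $c>0$, $\sB(u,c)$ is at most an absolute multiple of $\sB(u,v)+\sB(v,c)$. When $v\le4c$ this follows from \eqref{Bequiv} and the triangle inequality. When $v>4c$ it follows from \eqref{Bequiv} and $(\sqrt u-\sqrt c)^2\le4v\le16(\sqrt v-\sqrt c)^2$. Apply this with $c=E^i_sv_s$, and use $D^i_s(u_s)\le\int\sB(u_s,E^i_sv_s)\,d\rho_s$ and \eqref{dp}.
\end{proof}

We now compute the evolution of the conditional entropy. Fix $i$ and $g$, and put $f=g_r\rho_r$, $w=w_r$ and $z=g_r/E^i_rg_r$. The conditional density of particle $i$ under $f$ is $zw$. Define the functions of $r$
\begin{equation}\label{DJG}
\begin{gathered}
D=D^i_r(g_r),\qquad\cI=\cI_r(g_r),\\
J=\int|\nabla\log z|^2f,\qquad\Gamma=\int\big\|K*((z-1)w)\big\|_\infty^2\,f^{-i}.
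\end{gathered}
\end{equation}
The gradient in $J$ is taken in all the variables, so $J\ge\cI^i_r(g_r)$.

\begin{lemma}\label{lem.cond}
We have $\dfrac{dD}{dr}\ge J-\big(\sqrt{\cI}+\sqrt J\big)\sqrt{\Gamma/N}$.
\end{lemma}

\begin{proof}
Let $\varphi=\log E^i_rg_r=\log(f^{-i}/\rho_r^{-i})$, so that $D=\int f\log g_r-\int f^{-i}\varphi$. By \eqref{entid} the first term has derivative $\cI$.

Integrating \eqref{controlled} and \eqref{liouville} in $y$ shows that $f^{-i}$ and $\rho^{-i}$ solve Fokker--Planck equations. The $j$-th components of their drifts differ by
\[
2\int\nabla_{x^j}\log g_r\;zw\,dy+\frac{a_{ji}}N\delta_j,\qquad\delta_j=\big(K*((z-1)w)\big)(x^j).
\]
Therefore
\[
\frac d{dr}\int f^{-i}\varphi=\int\big(2\nabla\log g_r\cdot\nabla\varphi-|\nabla\varphi|^2\big)f+\frac1N\sum_{j\ne i}a_{ji}\int\delta_j\cdot\nabla_{x^j}\varphi\,f^{-i}.
\]
Since $\log z=\log g_r-\varphi$, subtraction gives
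\[
\frac{dD}{dr}=J-\frac1N\sum_{j\ne i}a_{ji}\int\delta_j\cdot\nabla_{x^j}\varphi\,f^{-i}.
\]
Conclude with the Cauchy--Schwarz inequality and $\|\nabla\varphi\|_{L^2(f)}\le\sqrt\cI+\sqrt J$.
\end{proof}

\begin{remark}\label{rem.bounded}
Pinsker's inequality gives $\Gamma\le2\|K\|_\infty^2D$, and hence $\frac{dD}{dr}\ge\frac34J-\frac1{4N}\cI-4\|K\|_\infty^2D$. Summing over $i$ and using \eqref{tensor} and \eqref{entid}, we obtain
\[
\Ent_{\rho_t}(g)\le2e^{4\|K\|_\infty^2t}\sum_iD^i_t(g).
\]
This is the model for the proof of Theorem \ref{thm.lsi}, in which no constant may depend on $\|K\|_\infty$.
\end{remark}

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{thm.harnack}}

Since $R_P$ increases with $P$, we are free to enlarge $P$, and we assume $P\ge2$. In both cases of the theorem, $U=\log h$ satisfies
\[
\partial_tU=\Delta U+|\nabla U|^2+B\cdot\nabla U+\sigma\dv B,
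\]
where $(B,\sigma)=(-b,1)$ or $(b,0)$. For $j\ne i$ write $B^j=(B^{-i})^j+\frac1Nk_j$, where $B^{-i}=\pm b^{-i}$ and $k_j=\pm a_{ji}K(x^j-y)$.

\medskip
\noindent\textit{Step 1 (the equation for the fiber norms).} For $m=\pm P$ put
\[
U_m=\frac1m\log\int e^{mU}dy,\qquad n_m=e^{m(U-U_m)},\qquad G_m=\int|\nabla\log n_m|^2n_m\,dy,
\]
with the gradient taken in all the variables. Each $n_m$ is a probability density in $y$, and $R_P(h)=\exp(U_P-U_{-P})$. A first derivative of $U_m$, in $t$ or in $\bx^{-i}$, is the $n_m$-average of the same derivative of $U$. From $\nabla\log n_m=m\nabla(U-U_m)$ we get
\[
\int\Delta U\,n_m\,dy=\Delta U_m-\frac{G_m}m,\qquad\int|\nabla U|^2n_m\,dy=|\nabla U_m|^2+\frac{G_m}{m^2}.
\]
Let $v_m=(v^j_m)_{j\ne i}$, where $v^j_m=\int k_jn_m\,dy$. Then
\[
\int k_j\cdot\nabla_{x^j}U\,n_m\,dy=v^j_m\cdot\nabla_{x^j}U_m+\frac1m\dv_{x^j}v^j_m-\frac1m\int(\dv_{x^j}k_j)\,n_m\,dy.
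\]
Averaging the equation for $U$ against $n_m$ therefore gives
\begin{equation}\label{Um}
\begin{split}
\partial_tU_m={}&\Delta U_m+|\nabla U_m|^2+B^{-i}\cdot\nabla U_m+\sigma\dv B^{-i}\\
&-\frac{m-1}{m^2}G_m+\frac1N\Big(v_m\cdot\nabla U_m+\frac1m\dv v_m\Big)+e_m,
\end{split}
\end{equation}
where
\[
e_m=\Big(\sigma-\frac1m\Big)\int\Big(\dv_yB^i+\frac1N\sum_{j\ne i}\dv_{x^j}k_j\Big)n_m\,dy.
\]
By \eqref{beta} and \eqref{Kfisher},
\begin{equation}\label{ve}
|v_m|\le C_0\sqrt{NG_m},\qquad|e_m|\le4C_0\,\chi\sqrt{G_m}.
\end{equation}
Here $\chi=0$ in the incompressible case and $\chi=1$ otherwise.

\medskip
\noindent\textit{Step 2 (a monotone quantity).} Let $\kappa\ge P$ be a constant to be chosen, and let $N\ge\kappa$. We abbreviate the indices $\pm P$ to $\pm$. Define
\[
\alpha_-=\lambda N,\qquad\alpha_+=\lambda N+\kappa,\qquad\Psi=\alpha_+U_+-\alpha_-U_-,\qquad Z=\int e^\Psi d\bx^{-i}.
\]
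Write $\xi_\pm=\nabla U_\pm$ and $\omega=\nabla\Psi$. We insert \eqref{Um} in $\frac{dZ}{dt}$, integrate by parts and use \eqref{beta}. The terms in $G_+$ and $G_-$ both have a favorable sign, and we obtain $\frac{dZ}{dt}\le\int\Sigma\,e^\Psi$, where
\begin{align*}
\Sigma={}&-|\omega|^2+\alpha_+|\xi_+|^2-\alpha_-|\xi_-|^2-\frac{\lambda N}{2P}(G_++G_-)+\kappa C_0\chi\sqrt N|\omega|\\
&+\sum_\pm\alpha_\pm\Big[\frac{|v_\pm|}N\Big(|\xi_\pm|+\frac{|\omega|}P\Big)+|e_\pm|\Big].
\end{align*}
We have $\xi_-=(\alpha_+\xi_+-\omega)/\alpha_-$ and $1\le\alpha_+/\alpha_-\le2$. Hence $|\xi_-|\le2|\xi_+|+|\omega|/P$, and
\[
\alpha_+|\xi_+|^2-\alpha_-|\xi_-|^2=\frac{\alpha_+}{\alpha_-}\big(2\xi_+\cdot\omega-\kappa|\xi_+|^2\big)-\frac{|\omega|^2}{\alpha_-}\le(16-\kappa)|\xi_+|^2+\frac14|\omega|^2.
\]
By \eqref{ve} and Young's inequality, the second line of $\Sigma$ is at most
\[
\sum_\pm8C_0\lambda\sqrt{NG_\pm}\Big(|\xi_+|+\frac{|\omega|}P+\chi\sqrt N\Big)\le\frac{\lambda N}{2P}(G_++G_-)+C_1\lambda P\Big(|\xi_+|^2+\frac{|\omega|^2}{P^2}+\chi N\Big),
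\]
with $C_1=192C_0^2$. Choose $P\ge4C_1\lambda$, and then $\kappa=16+C_1\lambda P$. This gives
\[
\Sigma\le-\tfrac12|\omega|^2+\kappa C_0\chi\sqrt N|\omega|+C_1\lambda P\chi N\le C\chi N.
\]
Thus $Z(t)\le e^{C\chi Nt}Z(0)$.

\medskip
\noindent\textit{Step 3 (conclusion).} We have $e^\Psi=R_P(h)^{\lambda N}e^{\kappa U_+}$. Initially $R_P(h_0)\le C_0^2$ and $U_+\le CN$, so $Z(t)\le e^{CN}$. By Jensen's inequality, $e^{-\kappa U_+}\le\int h^{-\kappa}dy$. Also $\int h_t^{-\kappa}d\bx\le e^{CN}$, by Lemma \ref{lem.moments} if $h=\rho$ and by the maximum principle otherwise. The Cauchy--Schwarz inequality now gives $\int R_P(h_t)^{\lambda N/2}\le e^{CN}$. Since $\lambda$ is arbitrary, the theorem follows.\qed

\subsection{Proof of Theorem \ref{thm.lsi}}

The condition on $p$ says that its conjugate exponent satisfies $p'<2d/(d-2)$. Fix $q\in(p',2d/(d-2))$. Then fix $P$ so large that Lemma \ref{lem.sob} applies with $\ell=d$, and
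\begin{equation}\label{exponents}
\frac1q+\frac2P\le\frac1{p'},\qquad\frac1\gamma:=\frac2q+\frac1P<1.
\end{equation}
From now on $R=R_P$. If $h$ is one of the functions $h_t$ in Theorem \ref{thm.harnack}, then for any time $r$, any $R_0\ge1$ and $N\ge N_0$,
\begin{equation}\label{tail}
\int R(h)^2\,1_{\{R(h)>R_0\}}\,d\rho_r\le\|\rho_r\|_2\Big(R_0^{-N}\int R(h)^{N+4}\Big)^{1/2}\le e^{CN}R_0^{-N/2}.
\end{equation}
A large constant $R_0$ therefore beats any given exponential in $N$.

We first show that a function which does not depend on $x^i$ acquires little dependence on $x^i$ in a short time.

\begin{lemma}\label{lem.small}
Let $A\ge1$ and $\theta\in(0,1)$. There are $\tau\in(0,1]$ and $N_0$ such that the following holds for $N\ge N_0$ and $t-s\le\tau$. If $g$ does not depend on $x^i$ and $|\log g|\le AN$, then
\[
Q^i(g)\le\frac\theta NQ(g)+e^{-N}.
\]
\end{lemma}

\begin{proof}
We use the notation \eqref{DJG}. We claim that for every $\eps>0$,
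\begin{equation}\label{Gamma}
\Gamma\le\eps J+C_\eps D+Ce^{-N}.
\end{equation}
Let $\widetilde R=\max(R(\rho_r),R(g_r))$ and $\psi=\sqrt z$. By Jensen's inequality,
\[
E^i_rg_r\ge\exp\int\log(g_rw)\,dy\ge\|1/g_r\|_P^{-1}\|1/w\|_P^{-1}.
\]
Hence $\|z\|_P\le\widetilde R^2$ and $\|\psi\|_P\le\widetilde R$. On a fiber where $\widetilde R\le R_0$, H\"older's inequality and \eqref{exponents} give
\[
\|K*((z-1)w)\|_\infty\le\|K\|_p\|\psi-1\|_q\|\psi+1\|_P\|w\|_P\le2C_0R_0^2\,\|\psi-1\|_q.
\]
Apply \eqref{sob1} to $\psi-1$, and note that $\int(\psi-1)^2w\,dy\le C\Ent_w(z)$ by \eqref{Bequiv}. So these fibers contribute at most $\eps J+C_{\eps,R_0}D$ to $\Gamma$.

On the other fibers we use $\|K*((z-1)w)\|_\infty\le C_0e^{2AN}\widetilde R$ and $f^{-i}\le e^{AN}\rho^{-i}_r$. By \eqref{tail}, applied to $\rho_r$ and to $g_r$, they contribute at most $Ce^{-N}$ once $R_0$ is fixed large enough. This proves \eqref{Gamma}.

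Lemma \ref{lem.cond}, Young's inequality and \eqref{Gamma} with $\eps=\theta/8$ give
\[
\frac{dD}{dr}\ge\frac34J-\frac\theta{4N}\cI-\frac2\theta\Gamma\ge\frac12J-\frac\theta{4N}\cI-C_\theta\big(D+e^{-N}\big).
\]
Choose $\tau$ with $C_\theta\tau\le1/4$. Since $D(t)=0$, for every $r\in[s,t]$ we have
\[
D(r)+\frac12\int_r^tJ\le X+\frac14\sup_{[s,t]}D,\qquad X=\frac\theta{4N}Q(g)+\frac14e^{-N}.
\]
It follows that $\sup D\le\frac43X$, and then that $Q^i(g)\le D(s)+\int_s^tJ\le\frac83X$.
\end{proof}

A general $g$ may concentrate particle $i$ at small scales, and then the proof of \eqref{Gamma} does not apply. The next estimate allows such concentration, at the price of a term proportional to the mass of $g$.

\begin{lemma}\label{lem.large}
Let $A\ge1$. If $N\ge N_0$, $t-s\le1$ and $|\log g|\le AN$, then
\[
Q^i(g)\le C\Big(D^i_t(g)+\int g\,d\rho_t\Big).
\]
\end{lemma}

\begin{proof}
By homogeneity we may assume $\int g\,d\rho_t=1$ and $|\log g|\le2AN$. We use the notation \eqref{DJG}, and all time integrals are over $[s,t]$. Put $Y=D(s)+\int J$, so that $Q^i(g)\le Y$.

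By \eqref{entid}, $\int\cI\le2AN$. By Lemma \ref{lem.moments}, $0\le H(f)\le\log\int f^2\le CN$. From \eqref{controlled} and \eqref{beta},
\begin{equation}\label{Hf}
\frac d{dr}H(f)=-I(f)+\int(\beta+2\nabla\log g_r)\cdot\nabla f\le-\frac12I(f)+C(N+\cI).
\end{equation}
Together with \eqref{tail}, these facts give
\begin{equation}\label{apriori}
\int_s^tI(f)\,dr\le CN,\qquad\sup_{r\in[s,t]}\int R(\rho_r)^2f\,d\bx\le C.
\end{equation}

Let $n=zw$, $S=H(f)-H(f^{-i})=\int f\log n\ge0$ and $G=\int|\nabla\log n|^2f$. The equation for the marginal gives
\[
\frac d{dr}H(f^{-i})=-I(f^{-i})+\int\beta^{-i}\cdot\nabla f^{-i}+2\int\nabla\log g_r\cdot\nabla\log f^{-i}\,f+\sum_{j\ne i}\frac{a_{ji}}N\int(K*n)(x^j)\cdot\nabla_{x^j}f^{-i}.
\]
Since $\int\nabla n\,dy=0$, the field $\nabla\log n$ is orthogonal in $L^2(f)$ to every field that does not depend on $y$. In particular $I(f)=G+I(f^{-i})$. Subtracting the last display from the identity in \eqref{Hf}, we get
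\begin{align*}
\frac{dS}{dr}={}&-G+2\int\nabla\log z\cdot\nabla\log n\,f+\int\beta^i\cdot\nabla_y\log n\,f\\
&+\sum_{j\ne i}\frac{a_{ji}}N\Big(\int\Phi(x^j-y)\cdot\nabla_{x^j}f-\int(K*n)(x^j)\cdot\nabla_{x^j}f^{-i}\Big).
\end{align*}
By \eqref{Kfisher},
\[
\frac{dS}{dr}\le-G+2\sqrt{JG}+C_0\sqrt G+C_0(1+\sqrt G)\sqrt{I(f)/N}\le-\frac12G+C\Big(J+1+\frac{I(f)}N\Big).
\]
On each fiber the Gibbs inequality gives $\int n\log w\,dy\le\frac12H(n)+\log\|w\|_2$. Since $S=D+\int f\log w$, it follows from \eqref{apriori} that $S\le2D+C$. Integrating in time, we obtain $\int G\le C(1+Y)$.

By \eqref{Kfisher}, \eqref{apriori} and $\|K*w\|_\infty\le C_0R(\rho_r)$, we have $\Gamma\le C(G+1)$. Integrating Lemma \ref{lem.cond} now yields
\[
Y\le D(t)+C\big(\sqrt{2A}+\sqrt{Y/N}\big)\sqrt{1+Y}.
\]
For large $N$ this implies $Y\le C(D(t)+1)$.
\end{proof}

Combining the two lemmas, we can propagate the Fisher information backward in time. This takes the place of the gradient bound used for Lipschitz drifts.

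\begin{proposition}\label{prop.fisher}
Let $A\ge1$ and $T_0>0$. If $N\ge N_0$, $t-s\le T_0$ and $1\le g\le e^{AN}$, then
\[
\sum_iD^i_s(g_s)+\int_s^t\cI_r(g_r)\,dr\le C\big(\cI_t(g)+Ne^{-N}\big).
\]
\end{proposition}

\begin{proof}
Take $\tau$ from Lemma \ref{lem.small} with $\theta=1/(2c_0^2)$, and suppose first that $t-s\le\tau$. Fix $i$ and put $\eta=e^{-N}$, $\hat g=E^i_tg$ and $e_i=\cI^i_t(g)+\eta$. Note that $1\le\hat g\le e^{AN}$. We split $g=g^0+g^1$ and $\hat g=h^0+h^1$, where
\begin{align*}
g^0&=\min(g,4\hat g)-\eta,&g^1&=(g-4\hat g)_++\eta,\\
h^0&=\min(\hat g,4g)-\eta,&h^1&=(\hat g-4g)_++\eta.
\end{align*}
These functions are positive and Lipschitz, and $g^1,h^1$ take values in $[e^{-N},e^{AN}]$.

\medskip
\noindent\textit{Step 1 (bounds at the terminal time).} We claim that
\begin{equation}\label{terminal}
D^i_t(g^1)+\int\Big(g^1+h^1+\big(\sqrt{g^0}-\sqrt{\hat g}\big)^2+\big(\sqrt{h^0}-\sqrt g\big)^2\Big)d\rho_t\le Ce_i.
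\end{equation}
Let $\zeta=\sqrt g-\sqrt{\hat g}$. Since $(u-4v)_+\le4(\sqrt u-\sqrt v)^2$, each term of the integrand is at most $4(\zeta^2+\eta)$. By \eqref{jensen} with exponent $q_0/2$, the left side of \eqref{terminal} is therefore at most
\[
C\eta+C\int\|\zeta\|^2_{L^{q_0}(w_t)}\,d\rho^{-i}_t.
\]
On the fibers where $R(\rho_t)\le R_0$ we apply \eqref{sob2} to $\sqrt g$, and they contribute at most $CR_0^2\,\cI^i_t(g)$. On the others $\zeta^2\le e^{AN}$, and by \eqref{tail} they contribute at most $C\eta$ if $R_0$ is fixed large enough.

\medskip
\noindent\textit{Step 2 (short intervals).} Apply Lemma \ref{lem.compare} to $g^0\le4\hat g$, Lemma \ref{lem.large} to $g^1$, and then Lemma \ref{lem.small} to $\hat g$. With \eqref{terminal} this gives
\[
Q^i(g)\le Q^i(g^0)+Q^i(g^1)\le c_0Q^i(\hat g)+Ce_i\le\frac{c_0\theta}NQ(\hat g)+Ce_i.
\]
Next apply Lemma \ref{lem.compare} to $h^0\le4g$. By \eqref{entid}, $Q(h^1)\le\Ent_{\rho_t}(h^1)\le(A+1)N\int h^1d\rho_t$. Thus
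\[
Q(\hat g)\le Q(h^0)+Q(h^1)\le c_0Q(g)+CNe_i.
\]
We conclude that $Q^i(g)\le\frac1{2N}Q(g)+Ce_i$. Summing over $i$ and using $Q(g)\le\sum_iQ^i(g)<\infty$, we get $\sum_iQ^i(g)\le C\sum_ie_i$. This is the assertion when $t-s\le\tau$.

\medskip
\noindent\textit{Step 3 (iteration).} Put $t_0=t$. If $t_k-s>\tau$, apply Step 2 on $[t_k-\tau,t_k]$ to $g_{t_k}$, which still takes values in $[1,e^{AN}]$. It provides a time $t_{k+1}\in[t_k-\tau,t_k-\tau/2]$ such that
\[
\cI_{t_{k+1}}(g_{t_{k+1}})+\int_{t_{k+1}}^{t_k}\cI_r(g_r)\,dr\le C\big(\cI_{t_k}(g_{t_k})+Ne^{-N}\big).
\]
After at most $2T_0/\tau$ steps we have $t_k-s\le\tau$. A last application of Step 2, on $[s,t_k]$, finishes the proof.
\end{proof}

Values of $g$ above $e^{AN}$ are handled by a cruder inequality.

\begin{lemma}\label{lem.crude}
There is a constant $C_2$ such that, for $N\ge N_0$ and all $g\ge0$ with $\sqrt g$ Lipschitz,
\[
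\Ent_{\rho_t}(g)\le C_2\,\cI_t(g)+C_2N\int g\,d\rho_t.
\]
\end{lemma}

\begin{proof}
By approximation and homogeneity we may assume that $g>0$ and that $f=g\rho_t$ is a probability density. The Gibbs inequality and Lemma \ref{lem.moments} with $m=-1$ give
\[
\Ent_{\rho_t}(g)=H(f)-\int f\log\rho_t\le2H(f)+CN.
\]
Tensorization for Lebesgue measure gives $H(f)\le\sum_i\int H(n_i)f^{-i}$, where $n_i=f/f^{-i}$. For fixed $i$, write $n_i=\psi^2w_t$ with $\psi^2=g/E^i_tg$. By \eqref{exponents} and \eqref{sob1},
\[
\|n_i\|_\gamma\le\|\psi\|_q^2\|w_t\|_P\le CR(\rho_t)^2\Big(1+\int|\nabla_y\psi|^2w_t\,dy\Big).
\]
Hence \eqref{jensen} gives
\[
\int H(n_i)f^{-i}\le C+C\,\cI^i_t(g)+2\gamma'\int f\log R(\rho_t).
\]
By the Gibbs inequality and Theorem \ref{thm.harnack} with $\lambda=4\gamma'$, the last term is at most $H(f)/(2N)+C$. Summing over $i$ gives $H(f)\le C\,\cI_t(g)+CN$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.lsi}]
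We write $\Ent=\Ent_{\rho_t}$.

\medskip
\noindent\textit{Step 1 (bounded functions).} By \eqref{entid}, \eqref{tensor} and Proposition \ref{prop.fisher} with $s=0$, for every $A\ge1$ and $\eps>0$ there are $C$ and $N_0$ such that
\begin{equation}\label{restricted}
\Ent(g)\le C\,\cI_t(g)+\eps\int g\,d\rho_t\qquad\text{if }N\ge N_0\text{ and }1\le g\le e^{AN}.
\end{equation}

\noindent\textit{Step 2 (general functions).} Let $g=u^2$ with $\int g\,d\rho_t=1$. We show that, for $N\ge N_0$,
\begin{equation}\label{defective}
\Ent(g)\le C\,\cI_t(g)+\tfrac12.
\end{equation}
If $\Ent(g)\ge2C_2N$, this follows from Lemma \ref{lem.crude}. So assume $\Ent(g)<2C_2N$. Let $M=e^{AN}$ and $m_*=\int_{\{g>M\}}g\,d\rho_t$. Since $\sB(g,1)\ge(AN-1)g$ on $\{g>M\}$, we have $m_*\le\Ent(g)/(AN-1)$. Fix $A$, depending only on $C_2$, so large that
\[
m_*\le\tfrac12,\qquad4(C_2N+2)m_*\le\tfrac12\Ent(g).
\]
Write $g=g^\flat+g^\sharp$, where $g^\flat=\min(g,4M)$.

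We have $0\le g^\sharp\le v:=4(\sqrt g-\sqrt M)_+^2$ and $c:=\int v\,d\rho_t\le4m_*$. If $c=0$ then $g^\sharp=0$. Otherwise, by Lemma \ref{lem.crude},
\[
\Ent(g^\sharp)\le\int\sB(g^\sharp,c)\,d\rho_t\le\int v\log_+\frac vc\,d\rho_t+c\le\Ent(v)+2c\le4C_2\,\cI_t(g)+\tfrac12\Ent(g).
\]
The mean of $g^\flat$ lies in $[\frac12,1]$. So \eqref{Bequiv} gives $\Ent(g^\flat)\le c_1\Ent(1+g^\flat)$ with an absolute constant $c_1$. Moreover $1\le1+g^\flat\le e^{(A+1)N}$ and $\cI_t(1+g^\flat)\le\cI_t(g)$. By \eqref{restricted} with $\eps=1/(8c_1)$, we get $\Ent(g^\flat)\le C\,\cI_t(g)+\frac14$. Subadditivity now gives \eqref{defective}.

\medskip
\noindent\textit{Step 3 (removing the defect).} If $\rho_t(u=0)\ge\frac12$, Jensen's inequality gives $\Ent(u^2)\ge(\log2)\int u^2d\rho_t$. Since $\log2>\frac12$, \eqref{defective} then implies $\int u^2d\rho_t\le C\int|\nabla u|^2d\rho_t$. For general $u$ with median $m$, apply this to $(u-m)_\pm$ to get $\Var_{\rho_t}(u)\le C\int|\nabla u|^2d\rho_t$. Rothaus' lemma \cite[Section 5.1]{BGL} states that
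\begin{equation}\label{rothaus}
\Ent(u^2)\le\Ent\Big(\big(u-\textstyle\int u\,d\rho_t\big)^2\Big)+2\Var_{\rho_t}(u).
\end{equation}
Together with \eqref{defective}, this proves \eqref{lsi} for $N\ge N_0$.

\medskip
\noindent\textit{Step 4 (small $N$).} For each $N<N_0$, Lemma \ref{lem.moments} bounds $\rho_t$ and $1/\rho_t$ in every $L^m(\T^{dN})$ with $m<\infty$. Apply \eqref{sob2} with $\ell=dN$, $w=\rho_t$ and exponents suited to this dimension. Then \eqref{lsi} follows from \eqref{rothaus} and \eqref{jensen}. Only finitely many values of $N$ are involved, so the proof is complete.
\end{proof}

\subsection{Proof of Theorem \ref{thm.unif}}

In the incompressible case, Steps 2--4 above are uniform in time. It is therefore enough to prove \eqref{restricted} uniformly in time. We do so by showing that the backward evolution forgets most of the entropy within a bounded time.

Let $\ov\rho_t=\bigotimes_i\ov\rho^i_t$, where the factors solve the mean field system
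\[
\partial_t\ov\rho^i=\Delta\ov\rho^i-\ov b^i\cdot\nabla\ov\rho^i,\qquad\ov b^i=F+\frac1N\sum_{j\ne i}a_{ij}K*\ov\rho^j,\qquad\ov\rho^i_0=\rho^i_0.
\]
Put $\Theta_t=\sum_i(b^i-\ov b^i(x^i))\cdot\nabla\log\ov\rho^i_t(x^i)$, so that
\begin{equation}\label{barrho}
\partial_t\ov\rho=\Delta\ov\rho-\dv(b\ov\rho)+\Theta\ov\rho.
\end{equation}
The maximum principle gives $C_0^{-1}\le\ov\rho^i_t\le C_0$. The logarithmic Sobolev inequality on $\T^d$, the Holley--Stroock lemma and tensorization \cite[Chapter 5]{BGL} then give, as in \cite{GLM},
\begin{equation}\label{barlsi}
H(\mu|\ov\rho_t)\le C\,I(\mu|\ov\rho_t).
\end{equation}
The next lemma is a variant of the main estimate of \cite{JW}. We include a proof because of the weights $a_{ij}$ and the decay in time.

\begin{lemma}\label{lem.theta}
There are $C,c>0$ such that every smooth positive probability density $\mu$ satisfies
\[
\Big|\int\Theta_t\,d\mu\Big|\le Ce^{-ct}\,I(\mu|\ov\rho_t)^{1/2}\big(1+H(\mu|\ov\rho_t)\big)^{1/2}.
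\]
\end{lemma}

\begin{proof}
We have $|\ov b^i|\le C$. Duhamel's formula and Gronwall's lemma with the kernel $r^{-1/2}$ give, for $0<r\le1$,
\[
\|\nabla\ov\rho^i_{t+r}\|_\infty\le C\min\big(\|\nabla\ov\rho^i_t\|_\infty,\ r^{-1/2}\|\ov\rho^i_t-1\|_\infty\big).
\]
In particular $\nabla\ov\rho^i$ is bounded for all times. Since $\dv\ov b^i=0$, the energy estimate gives exponential decay of $\|\ov\rho^i_t-1\|_2$. Interpolating with the gradient bound gives exponential decay of $\|\ov\rho^i_t-1\|_\infty$. Hence $\|\nabla\ov\rho^i_t\|_\infty\le Ce^{-ct}$.

Write $\Theta=\frac1N\sum_{i\ne j}r_{ij}(x^i,x^j)$, where
\[
r_{ij}(x,y)=\ell(x)\cdot\big(K(x-y)-K*\ov\rho^j(x)\big),\qquad\ell=a_{ij}\nabla\log\ov\rho^i.
\]
This function has mean zero in $y$ under $\ov\rho^j$. Since $\dv K=0$, it also has mean zero in $x$ under $\ov\rho^i$. For fixed $x$, the function
\[
y\mapsto r_{ij}(x,y)\ov\rho^j(y)+\dv_y\big(\ov\rho^j(y)V(x-y)^\top\ell(x)\big)
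\]
has integral zero and is bounded by $Ce^{-ct}$, because the terms containing $K(x-y)$ cancel. The operator $\nabla\Delta^{-1}$ has an integrable kernel on $\T^d$. We can therefore write
\[
r_{ij}\,\ov\rho^j=\dv_y(\ov\rho^j\zeta_{ij}),\qquad|\zeta_{ij}|\le Ce^{-ct}.
\]
Subtracting from $\zeta_{ij}$ its mean in $x$ under $\ov\rho^i$ does not affect this identity, so we take that mean to be zero. Integration by parts gives
\[
\int\Theta\,d\mu=-\sum_j\int\Xi_j\cdot\nabla_{x^j}\log\frac\mu{\ov\rho}\,d\mu,\qquad\Xi_j=\frac1N\sum_{i\ne j}\zeta_{ij}(x^i,x^j).
\]
Under $\ov\rho$, and conditionally on $x^j$, the terms of $\Xi_j$ are independent, centered and bounded. Hoeffding's inequality gives $\int\exp(C^{-1}Ne^{2ct}|\Xi_j|^2)\,d\ov\rho\le2$. By the Gibbs inequality,
\[
\sum_j\int|\Xi_j|^2d\mu\le Ce^{-2ct}\big(1+H(\mu|\ov\rho)\big).
\]
The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

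\begin{lemma}\label{lem.forget}
For every $\eps>0$ there is $T_0$, independent of $N$, with the following property. If $t\ge2T_0$ and $g>0$, there is $s\in[t-T_0,t]$ such that
\[
\Ent_{\rho_s}(g_s)\le\eps\Big(\Ent_{\rho_t}(g)+\int g\,d\rho_t\Big).
\]
\end{lemma}

\begin{proof}
Assume $\int g\,d\rho_t=1$. Put $f_s=g_s\rho_s$, $\ov H(s)=H(f_s|\ov\rho_s)$ and $\ov I(s)=I(f_s|\ov\rho_s)$. We begin with a version of the controlled entropy estimate of \cite{JZ}. By \eqref{controlled}, \eqref{barrho} and Lemma \ref{lem.theta},
\begin{equation}\label{ctrl}
\begin{split}
\frac{d\ov H}{ds}&=-\ov I+2\int\nabla\log g_s\cdot\nabla\log\frac{f_s}{\ov\rho_s}\,f_s-\int\Theta_sf_s\\
&\le-\frac12\ov I+4\,\cI_s(g_s)+Ce^{-2cs}(1+\ov H).
\end{split}
\end{equation}
Since $\ov H(0)=\Ent_{\rho_0}(g_0)$, Gronwall's lemma, \eqref{entid} and \eqref{barlsi} give
\begin{equation}\label{intH}
\int_0^t\ov H(s)\,ds\le C\int_0^t\ov I(s)\,ds\le C\big(\Ent_{\rho_t}(g)+1\big).
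\end{equation}

It remains to pass from $\ov\rho_s$ back to $\rho_s$. Let $h_s=\rho_s/\ov\rho_s$. For $\delta\in(0,1)$, put $Z=\int h_s^{-\delta}d\ov\rho_s$ and $\mu=Z^{-1}h_s^{-\delta}\ov\rho_s$. By \eqref{liouville} and \eqref{barrho},
\[
\frac d{ds}\log Z=(1+\delta)\Big(\int\Theta_s\,d\mu-\frac1\delta I(\mu|\ov\rho_s)\Big).
\]
Lemma \ref{lem.theta} and \eqref{barlsi} give $\int\Theta_s\,d\mu\le Ce^{-cs}(1+I(\mu|\ov\rho_s))$. Thus, for a fixed small $\delta$, we have $Z\le C$ at all times.

Taking $g=1$ in \eqref{ctrl} and using \eqref{barlsi} shows that $H(\rho_s|\ov\rho_s)$ decays exponentially, uniformly in $N$. So $h_s\to1$ in $\ov\rho_s$-probability, while $h_s^{-\delta/2}$ stays bounded in $L^2(\ov\rho_s)$. Hence
\[
\frac2\delta\log\int h_s^{-\delta/2}d\ov\rho_s\le\varpi(s),
\]
where $\varpi$ depends only on $d,p,C_0$ and tends to zero as $s\to\infty$. By the Gibbs inequality,
\[
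\Ent_{\rho_s}(g_s)=\ov H(s)-\int f_s\log h_s\le\Big(1+\frac2\delta\Big)\ov H(s)+\varpi(s).
\]
By \eqref{intH}, some $s\in[t-T_0,t]$ satisfies $\ov H(s)\le CT_0^{-1}(\Ent_{\rho_t}(g)+1)$. Since $s\ge T_0$, the lemma follows by taking $T_0$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.unif}]
Let $A\ge1$ and $\eps\in(0,1)$, and take $T_0$ from Lemma \ref{lem.forget} with $\eps/4$ in place of $\eps$. For $t\le2T_0$, \eqref{restricted} has already been proved. Let $t\ge2T_0$ and $1\le g\le e^{AN}$, and take $s$ from that lemma. By \eqref{entid} and Proposition \ref{prop.fisher},
\[
\Ent_{\rho_t}(g)\le\frac\eps4\Big(\Ent_{\rho_t}(g)+\int g\,d\rho_t\Big)+C\big(\cI_t(g)+Ne^{-N}\big).
\]
This gives \eqref{restricted} with $C$ and $N_0$ independent of $t$. Steps 2--4 of the proof of Theorem \ref{thm.lsi} complete the argument.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
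Linearization, Herbst's argument and the Otto--Villani theorem derive the Poincar\'e inequality, the Gaussian tail bound and Talagrand's inequality from \eqref{lsi}, with the stated constants \cite[Chapters 5 and 9]{BGL}. We apply the last of these to the smooth systems, and pass to the weak limit in its dual form. Finally, for $k\le2$ the function $\bx\mapsto{\bf d}_k(m^N_{\bx},m)$ is $N^{-1/2}$-Lipschitz.
\end{proof}

\begin{thebibliography}{GLNW26}

\bibitem[BGL14]{BGL} D.~Bakry, I.~Gentil and M.~Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.

\bibitem[CMT15]{CMT} P.~Caputo, G.~Menz and P.~Tetali. Approximate tensorization of entropy at high temperature. \emph{Ann. Fac. Sci. Toulouse Math.}, 24:691--716, 2015.

\bibitem[DLR20]{DLR} F.~Delarue, D.~Lacker and K.~Ramanan. From the master equation to mean field game limit theory: large deviations and concentration of measure. \emph{Ann. Probab.}, 48:211--263, 2020.

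\bibitem[FHM14]{FHM} N.~Fournier, M.~Hauray and S.~Mischler. Propagation of chaos for the 2D viscous vortex model. \emph{J. Eur. Math. Soc.}, 16:1423--1466, 2014.

\bibitem[GLM21]{GLM} A.~Guillin, P.~Le Bris and P.~Monmarch\'e. Uniform in time propagation of chaos for the 2D vortex model and other singular stochastic systems. arXiv:2108.08675.

\bibitem[GLNW26]{GLNW} A.~Guillin, W.~Liu, B.~Nectoux and L.~Wu. From one particle to $N$ particles: uniform transport-information and log-Sobolev inequalities for Coulomb gases on the torus. arXiv:2610.35350.

\bibitem[JW18]{JW} P.-E.~Jabin and Z.~Wang. Quantitative estimates of propagation of chaos for stochastic systems with $W^{-1,\infty}$ kernels. \emph{Invent. Math.}, 214:523--591, 2018.

\bibitem[JZ24]{JZ} J.~Jackson and A.~Zitridis. Concentration bounds for stochastic systems with singular kernels. arXiv:2406.02848.

\bibitem[Lac21]{Lac} D.~Lacker. Hierarchies, entropy, and quantitative propagation of chaos for mean field diffusions. arXiv:2105.02983.

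\bibitem[Mal01]{Mal} F.~Malrieu. Logarithmic Sobolev inequalities for some nonlinear PDE's. \emph{Stochastic Process. Appl.}, 95:109--132, 2001.

\bibitem[MRW24]{MRW} P.~Monmarch\'e, Z.~Ren and S.~Wang. Time-uniform log-Sobolev inequalities and applications to propagation of chaos. arXiv:2401.07966.

\bibitem[Mos64]{Mos} J.~Moser. A Harnack inequality for parabolic differential equations. \emph{Comm. Pure Appl. Math.}, 17:101--134, 1964.

\end{thebibliography}

\end{document}
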